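\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title[Dimension of Julia sets of H\'enon maps]{Hausdorff dimension of
Julia sets and basin boundaries of complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37F80, 37F35, 32H50, 28A80.}

\begin{abstract} For a complex H\'enon map, we show that either some
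holomorphic slice of the forward Julia set $J^+$ is a totally disconnected
set of finite length, or there is $t>1$ such that all slices have Hausdorff
dimension at least $t$. No hyperbolicity is assumed. It follows that
$J^+$ has Hausdorff dimension greater than $3$ for every dissipative map with
a periodic point which is not a saddle. In particular, the boundary of
every attracting basin has Hausdorff dimension greater than~$3$.
\end{abstract}

\maketitle

By a complex H\'enon map we mean a finite composition $f$ of automorphisms
of $\C^2$ of the form $(z,w)\mapsto(w,P(w)-az)$, where $a\ne0$ and $P$ is a
polynomial of degree at least $2$. Up to conjugacy, these are all the
polynomial automorphisms of $\C^2$ with positive entropy \cite{FM}. We write
$d$ for the degree of $f$ and $\Jac f$ for its constant Jacobian determinant.
The map is dissipative if $|\Jac f|<1$. Let $K^+$ and $K^-$ be the sets of
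points with bounded forward and backward orbit, respectively. The Julia
sets of $f$ are $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The boundary
of the basin of any attracting cycle is equal to $J^+$, see \cite{BS2}.

As in \cite{CD}, a holomorphic map $\psi:\D\to\C^2$ of the open unit disc is
called a \emph{transversal} if its image meets both $K^+$ and
$\C^2\setminus K^+$. We do not require $\psi$ to be injective. The
\emph{slice} $J_\psi$ is the boundary in $\D$ of $\psi^{-1}(K^+)$. It is
non-empty, $\psi$ maps it into $J^+$, and it plays the role of the Julia set
of a polynomial in one variable. We denote the Hausdorff dimension by
$\dim_H$ and the $t$-dimensional Hausdorff measure by $\HH^t$. The length
of a set is its $\HH^1$ measure.

Our main result is a dichotomy.

\begin{thm*} For every complex H\'enon map $f$, exactly one of the following
holds.
\begin{itemize}
\item[(a)] Some transversal with values in $K^-$ has a totally disconnected
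slice of finite length.
\item[(b)] There is $t>1$ such that $\dim_H(J_\psi)\ge t$ for every
transversal $\psi$.
\end{itemize}
In case \textup{(b)}, every non-empty relatively open subset of $J^+$ has
Hausdorff dimension greater than $3$. If in addition $|\Jac f|\le1$, then for
every saddle periodic point $p$ there is a compact invariant hyperbolic set
$\Lambda\subset J$ with $\dim_H(\Lambda\cap W^u(p))>1$.
\end{thm*}

\begin{cor*} Case \textup{(b)} holds, and hence $\dim_H(J^+)>3$, under each
of the following assumptions:
\begin{itemize}
\item[(i)] the interior of $K^+$ meets $J^-$;
\item[(ii)] $f$ is dissipative and has a periodic point which is not a saddle;
\item[(iii)] $J$ is connected and $|\Jac f|\le 1$.
\end{itemize}
In particular, the boundary of every attracting basin of a complex H\'enon map
has Hausdorff dimension greater than $3$.
\end{cor*}

In one variable, Zdunik \cite{Z} proved that a connected polynomial Julia set
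has dimension greater than $1$ unless it is a circle or a segment. Przytycki
\cite{P} obtained the corresponding statement for the hyperbolic dimension of
boundaries of simply connected attracting basins. Zdunik's theorem was
extended by Przytycki and Zdunik \cite{PZ} to polynomial Julia sets which
are not totally disconnected, and by Gao and Xu \cite{GX} to connected Julia
sets of rational maps.

In two variables, the basin of an attracting fixed point is a Runge
Fatou--Bieberbach domain, so its boundary has dimension at least $3$ (see
\cite{W2,PW}). General Fatou--Bieberbach domains can have smooth boundary
\cite{St}, and for basins of H\'enon maps the dimension can be arbitrarily
close to $3$ (see \cite{W1,W2}). The problem is whether a H\'enon map can
attain the value $3$. Bedford and Kim \cite{BK} showed that $J^+$ is never a
$C^1$ manifold. Cantat and Dujardin \cite{CD} showed that a slice is never a
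$C^1$ curve, or even a rectifiable one. They deduced that the unstable slices
have dimension greater than $1$ when $f$ is dissipative and
\emph{hyperbolic} and $J$ is \emph{connected} \cite[Corollary~3.9]{CD}. This
is the closest earlier result known to us. Our theorem requires neither
hyperbolicity nor connectedness of $J$.

If $|\Jac f|<d^{-2}$, the corollary applies whenever $\inter K^+$ has a
periodic component. Indeed, by \cite{LP} such a component is either a
semi-parabolic basin, which gives (ii), or contains a limit point of one of
its orbits, which gives (i). We do not know whether (b) follows from the
existence of a component of $\inter K^+$ disjoint from $J^-$, such as a
rotation domain of a volume preserving map.

The proof is based on the counting argument used by Bara\'nski, Karpi\'nska
and Zdunik \cite{BKZ} for meromorphic maps with logarithmic tracts. There,
the inverse images strung along one curve have total size bounded below in
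terms of the length of the curve. Many disjoint curves make the sum of the
contraction ratios greater than $1$, which gives a Cantor set of dimension
greater than $1$. We have no tracts and no periodicity. Our chains of discs
are placed near the points where the Green function is maximal on concentric
circles, and disjoint chains are obtained by pushing them off a rectifiable
set. The use of maximum points comes from Wiman--Valiron theory, which was
combined with the method of \cite{BKZ} by Waterman \cite{Wa}. We normalize
holomorphic discs by the size of the Green function, as Bedford and Smillie do
in \cite{BS8}. The principle that uniform non-flatness raises the dimension
of a continuum is due to Bishop and Jones \cite{BJ}. To get non-flatness we
use the following rigidity result \cite[Theorem~C and Corollary~2.8]{CD}.

\begin{thm}[Cantat, Dujardin]\label{thm:CD} If a transversal $\psi$ is an
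embedding, then $J_\psi$ is not a $C^1$ curve.
\end{thm}

Fix a complex H\'enon map $f$. We recall some standard facts from
\cite{FM,BS1}. The Green functions
\[
G^\pm=\lim_{n\to\infty}d^{-n}\log^+\|f^{\pm n}\|
\]
are continuous, non-negative and plurisubharmonic on $\C^2$. The function
$G^\pm$ vanishes exactly on $K^\pm$, is pluriharmonic outside $K^\pm$, and
satisfies $G^\pm\circ f=d^{\pm1}G^\pm$. The function $\max(G^+,G^-)$ is proper.
Moreover,
\begin{equation}\label{eq:int}
K^-=J^-\ \text{ if }|\Jac f|<1,\qquad
\inter K^-=\inter K^+\ \text{ if }|\Jac f|=1.
\end{equation}

Throughout, $B(y,\rho)$ is the \emph{closed} disc in $\C$ with center $y$ and
radius $\rho$. The space of holomorphic maps $\D\to\C^2$ carries the topology
of locally uniform convergence. For such a map $\psi$ and a disc
$B=B(y,\rho)\subset\D$, put
\[
g_\psi=G^+\circ\psi,\qquad M_\psi(y,\rho)=\max_B g_\psi,\qquad
a_B(z)=y+\rho z.
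\]

\begin{lem}\label{lem:basic} The map $\psi$ is a transversal if and only if
$g_\psi$ is not harmonic. In this case $J_\psi$ consists of the points near
which $g_\psi$ is not harmonic, and it has no isolated points. If $J_\psi$ is
totally disconnected, then $J_\psi=\psi^{-1}(K^+)$.
\end{lem}
\begin{proof} Near a point outside the boundary of $\{g_\psi=0\}$, the
function $g_\psi$ is either positive or identically zero, so it is harmonic.
Near a point of this boundary it is not harmonic, by the minimum principle.
An isolated singularity of a continuous harmonic function is removable.
Finally, a closed totally disconnected subset of $\D$ does not separate $\D$.
So if $J_\psi$ is totally disconnected, then $g_\psi>0$ on the whole of
$\D\setminus J_\psi$.
\end{proof}

We call a disc $B=B(y,\rho)\subset\D$ \emph{good} for $\psi$ if
\begin{equation}\label{eq:good}
6\,g_\psi(y)<M_\psi(y,2\rho/3)\qquad\text{and}\qquad
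M_\psi(y,\rho)<8\,M_\psi(y,2\rho/3).
\end{equation}
If $g_\psi$ were harmonic in $\inter B$, Harnack's inequality would give
$M_\psi(y,2\rho/3)\le5g_\psi(y)$. Hence every good disc meets $J_\psi$. For
fixed $B$, condition \eqref{eq:good} is open in $\psi$. It is also unchanged
when $g_\psi$ is multiplied by a positive constant. Consequently, for any
discs $B,B'\subset\D$ and any $n\in\Z$,
\begin{equation}\label{eq:hered}
B'\text{ is good for }f^n\circ\psi\circ a_B
\iff a_B(B')\text{ is good for }\psi .
\end{equation}
A \emph{good family} is a finite family of pairwise disjoint good discs. Its
\emph{size} is the sum of their radii.

Without hyperbolicity, $g_\psi$ may decay very fast near a point of $J_\psi$,
so that no small disc centered there is good. The next lemma shows that
a chain of good discs can always take its place.

\begin{lem}\label{lem:chain} Let $\psi$ be a transversal, $x\in J_\psi$ and
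$B(x,R)\subset\D$. Then $B(x,R)$ contains a good family of size at least
$R/18$.
\end{lem}
\begin{proof} The function $M(s)=M_\psi(x,s)$ is continuous and
non-decreasing on $[0,R]$, and it vanishes only at $s=0$. So there are radii
$R=s_0>s_1>\cdots$, tending to $0$, with
\[
M(s_j)=7^{-j}M(R).
\]
For $j\ge1$ let $\ell_j=s_{j-1}-s_j$, so that $\sum_j\ell_j=R$. Call $j$
regular if $\ell_{j+1}\le2\ell_j$. The sum of $\ell_j$ over the remaining
indices is at most $\frac12\sum_j\ell_{j+1}\le R/2$. Hence there is a finite
set $I$ of regular indices with
\begin{equation}\label{eq:regular}
\sum_{j\in I}\ell_j\ge R/3.
\end{equation}

Let $j\in I$. Since $g_\psi$ is subharmonic, there is a point $z_j$ with
$|z_j-x|=s_j$ and $g_\psi(z_j)=M(s_j)$. Let $y_j$ be the point of the segment
$[x,z_j]$ with $|y_j-x|=s_{j+1}$, and put
\[
\rho_j=\ell_j+\ell_{j+1},\qquad B_j=B(y_j,\rho_j).
\]
Then $B_j\subset B(x,s_{j-1})$ and, by regularity,
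$|z_j-y_j|=\ell_{j+1}\le2\rho_j/3$. Therefore
\[
g_\psi(y_j)\le M(s_j)/7,\qquad M_\psi(y_j,2\rho_j/3)\ge M(s_j)>0,\qquad
M_\psi(y_j,\rho_j)\le7M(s_j),
\]
and $B_j$ is good.

By the Vitali covering lemma there is $I'\subset I$ such that the discs
$B_j$, $j\in I'$, are pairwise disjoint and the discs $B(y_j,3\rho_j)$,
$j\in I'$, cover $\bigcup_{j\in I}B_j$. The map $z\mapsto|z-x|$ is
$1$-Lipschitz, and the image of $B_j$ contains $[s_j,s_{j-1}]$. Thus
\eqref{eq:regular} gives $6\sum_{j\in I'}\rho_j\ge R/3$.
\end{proof}

The dynamics brings good discs to a definite scale. For $\eta\ge0$, let
$\FF_\eta$ be the set of holomorphic maps
$\phi:\D\to\{G^+\le1,\ G^-\le\eta\}$ such that
\[
M_\phi(0,2/3)\ge\max\Big(6\,g_\phi(0),\frac1{8d}\Big).
\]
By Montel's theorem $\FF_\eta$ is compact, and by Harnack's inequality all its
elements are transversals. The sets $\FF_\eta$ decrease to $\FF_0$ as
$\eta\searrow0$, and the elements of $\FF_0$ take values in $K^-$. If
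$B=B(y,\rho)$ is good for $\psi$, define the integer $n=n(\psi,B)$ and the map
$\psi^B$ by
\[
\frac1d<d^nM_\psi(y,\rho)\le1,\qquad \psi^B=f^n\circ\psi\circ a_B.
\]
From \eqref{eq:good} and the functional equations for $G^\pm$ we get
\begin{equation}\label{eq:return}
\psi^B\in\FF_\eta\quad\text{whenever}\quad
G^-\circ\psi\le d^{\,n(\psi,B)}\eta\ \text{ on }B.
\end{equation}

Statements (a) and (b) clearly exclude each other. \emph{From now until the
end of the proof of Theorem~\ref{thm:final}, we assume that \textup{(a)} does
not hold.}

\begin{lem}\label{lem:line} There is $\delta\in(0,1)$ with the following
property. If $\psi$ is a transversal with values in $K^-$, $B$ is a good disc
of radius $\rho$, and $L\subset\C$ is a straight line, then $B$ contains a good
disc $B'$ of radius at least $\delta\rho$ with $\dist(B',L)\ge\delta\rho$.
\end{lem}
\begin{proof} We have $\psi^B\in\FF_0$ by \eqref{eq:return}. In view of
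\eqref{eq:hered}, it is enough to find $\delta$ such that for every
$\phi\in\FF_0$ and every line $L$ there is a good disc for $\phi$ whose radius
and distance from $L$ are both at least $\delta$. We may consider only lines
meeting $B(0,2)$, since the others are at distance at least $1$ from $\D$.
The pairs $(\phi,L)$ then form a compact space.

Fix such a pair and suppose that $J_\phi\subset L$. Then $J_\phi$ has finite
length. As (a) fails, $J_\phi$ is not totally disconnected, so it contains a
segment. Take a small open disc $U$ centered at an inner point of this segment
at which $\phi'\ne0$. Then $\phi$ embeds $U$ and $J_\phi\cap U=L\cap U$,
contrary to Theorem~\ref{thm:CD}.

So there is a point in $J_\phi\setminus L$, and Lemma~\ref{lem:chain} gives a
good disc for $\phi$ disjoint from $L$. For all pairs close to $(\phi,L)$, the
same disc is good and its distance from the line is bounded below. The lemma
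follows by compactness.
\end{proof}

The main step is to construct an expanding Cantor set in every slice.

\begin{prop}\label{prop:X} There is $t>1$ such that for every transversal
$\psi$ the slice $J_\psi$ contains a Cantor set $X$ with $\HH^t(X)>0$.
Moreover, there are $c>0$ and $\lambda>1$ such that
\begin{equation}\label{eq:exp}
\|(f^{j+l}\circ\psi)'(x)\|\ge c\lambda^l\,\|(f^j\circ\psi)'(x)\|>0
\end{equation}
for all $x\in X$ and all integers $j,l\ge0$.
\end{prop}

The construction rests on the following counterpart of the estimate for the
sum of derivatives in \cite{BKZ}.

\begin{lem}\label{lem:sum} Every transversal $\psi$ with values in $K^-$ has
good families of arbitrarily large size.
\end{lem}
\begin{proof} Suppose that all good families have size at most $S<\infty$. For
a compact set $E\subset J_\psi$ and $0<r<\dist(E,\partial\D)$, let $N(E,r)$ be
the largest number of pairwise disjoint discs of radius $r$ with centers in
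$E$. By maximality, $E$ is covered by $N(E,r)$ discs of radius $2r$. Applying
Lemma~\ref{lem:chain} in each of the disjoint discs, we see that
\begin{equation}\label{eq:pack}
\{z:\dist(z,E)\le r\}\ \text{ contains a good family of size at least }\
\frac{rN(E,r)}{18}.
\end{equation}

Take a disc $B_0\subset\D$ centered at a point of $J_\psi$ and let
$Y=J_\psi\cap B_0$. By \eqref{eq:pack}, $rN(Y,r)\le18S$ for all small $r$, so
$Y$ has finite length. Since (a) fails, the slice of $\psi\circ a_{B_0}$ is not
totally disconnected. Hence $Y$ contains a non-degenerate continuum of finite
length. Such a continuum is arcwise connected \cite[Chapter~3]{Fa}, so $Y$
contains a rectifiable arc. Let $\gamma:[0,T]\to Y$ be its parametrization by
arc length.

We claim that there are a compact set $A\subset[0,T]$ of Lebesgue measure
$|A|>0$ and a number $e\in\C$ with $|e|=1$, such that
\begin{equation}\label{eq:flat}
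|\gamma(s')-\gamma(s)-(s'-s)e|\le\frac\delta5\,|s'-s|
\end{equation}
for all $s,s'\in A$. Indeed, for $e$ in a countable dense subset of the unit
circle and an integer $k\ge1$, let $A_{e,k}$ be the set of $s$ for which
\eqref{eq:flat} holds for all $s'\in[0,T]$ with $|s'-s|<1/k$. These sets are
closed. They cover almost all of $[0,T]$, because $\gamma'$ exists and has
modulus $1$ almost everywhere. We can take for $A$ the intersection of one of
them with a suitable closed interval shorter than $1/k$.

Let $E=\gamma(A)$. For $s,s'\in A$ and $x=\gamma(s)$, $x'=\gamma(s')$,
inequality \eqref{eq:flat} gives
\begin{equation}\label{eq:cone}
|s'-s|\le\frac54\,|x'-x|,\qquad \dist(x',x+\R e)\le\frac\delta4\,|x'-x|.
\end{equation}
By the first of these inequalities, the part of $A$ mapped into a disc of
radius $2r$ has diameter at most $5r$. Hence
\begin{equation}\label{eq:length}
rN(E,r)\ge|A|/5.
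\end{equation}
By the second one, the part of $E$ in any disc of radius $\rho$ lies within
distance $\delta\rho/2$ of a straight line. So, by Lemma~\ref{lem:line}, every
good disc of radius $\rho$ contains a good disc of radius at least $\delta\rho$
which is disjoint from $E$. We make this replacement in the family from
\eqref{eq:pack} and use \eqref{eq:length}. For every small $r$, we obtain a
good family $\GG_r$ of size at least $\delta|A|/90$, contained in
\[
\{z:0<\dist(z,E)\le r\}.
\]

The union of the discs of $\GG_r$ is compact, so it has positive distance
from $E$. We can therefore choose $r_1>r_2>\cdots$ so that these unions are
pairwise disjoint. Then $\GG_{r_1}\cup\dots\cup\GG_{r_m}$ is a good family of
size at least $m\delta|A|/90$, which exceeds $S$ for large $m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:X}]
Let $\phi\in\FF_0$. The zeros of $\phi'$ are isolated and $J_\phi$ has no
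isolated points. Hence there is a closed disc $U\subset\D$ of radius at most
$1/2$, centered at a point of $J_\phi$, on which $\phi'\ne0$ and $g_\phi<1/d$.
By Lemma~\ref{lem:sum} applied to $\phi\circ a_U$, the disc $U$ contains a good
family for $\phi$ of size greater than $1$. For all maps $\chi$ in a small open
neighborhood of $\phi$ this family is still good, the integers $n(\chi,B)$
for its discs $B$ are positive and bounded, and $\|\chi'\|$ is bounded away
from $0$ and $\infty$ on $U$.

Finitely many such neighborhoods cover $\FF_0$. Since the compact sets
$\FF_\eta$ decrease to $\FF_0$, the same neighborhoods cover $\FF_\eta$ for
some $\eta>0$. We can thus assign to each $\phi\in\FF_\eta$ a good family
$\GG(\phi)$, taken from a finite list of families of size greater than $1$,
whose discs have radii at most $1/2$. There are constants $t>1$, $\beta>0$ and
$C,N\ge1$, independent of $\phi$, such that distinct discs of $\GG(\phi)$ are
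at distance at least $\beta$,
\begin{equation}\label{eq:pressure}
\sum_{B(y,\rho)\in\GG(\phi)}\rho^t\ge1,
\end{equation}
and for every $B\in\GG(\phi)$,
\begin{equation}\label{eq:bounds}
1\le n(\phi,B)\le N,\qquad C^{-1}\le\|\phi'\|\le C\ \text{ on }B.
\end{equation}
In particular, $\phi^B\in\FF_\eta$ for $B\in\GG(\phi)$, by \eqref{eq:return}.

Now let $\psi$ be any transversal. By Lemma~\ref{lem:chain}, there are good
discs $Q$ in every neighborhood of a given point of $J_\psi$. As the
neighborhood shrinks, $n(\psi,Q)\to\infty$ while $G^-\circ\psi$ stays bounded.
So \eqref{eq:return} provides a good disc $Q_0$ with $n(\psi,Q_0)\ge0$ and
$\psi^{Q_0}\in\FF_\eta$.

We build a tree of discs with root $Q_0$. If $Q$ is good for $\psi$ and
$\psi^Q\in\FF_\eta$, the children of $Q$ are the discs $Q'=a_Q(B)$ with
$B\in\GG(\psi^Q)$. They are good for $\psi$ by \eqref{eq:hered}, and
\[
n(\psi,Q')=n(\psi,Q)+n(\psi^Q,B),\qquad \psi^{Q'}=(\psi^Q)^B\in\FF_\eta,
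\]
so the construction can be continued. Let $X$ be the set of points which
belong to a disc of every generation. Each disc has at least two children,
they are disjoint, and the radii tend to $0$, so $X$ is a Cantor set. All the
discs meet $J_\psi$, hence $X\subset J_\psi$.

Define a measure $\nu$ on $X$ as follows. The mass of $Q_0$ is the $t$-th power
of its radius, and the mass of each disc is divided among its children in
proportion to the $t$-th powers of their radii. By \eqref{eq:pressure}, a disc
of the tree with radius $\rho$ has mass at most $\rho^t$. In particular, $\nu$
has no atoms. Let $V\subset X$ have at least two points, and let $\rho$ be the
radius of the smallest disc of the tree containing $V$. Then $V$ meets two
children of this disc, so $\diam V\ge\beta\rho$ and
\[
\nu(V)\le\rho^t\le\beta^{-t}(\diam V)^t.
\]
It follows that $\HH^t(X)\ge\beta^t\nu(X)>0$.

It remains to prove \eqref{eq:exp}. Let $x\in X$ and
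$v_j=\|(f^j\circ\psi)'(x)\|$. Let $Q_0\supset Q_1\supset\cdots$ be the discs of
the tree containing $x$, let $\rho_k$ be the radius of $Q_k$, and let
$n_k=n(\psi,Q_k)$. By the construction and \eqref{eq:bounds},
\[
C^{-1}\le\rho_kv_{n_k}\le C,\qquad \rho_{k+1}\le\rho_k/2,\qquad
1\le n_{k+1}-n_k\le N.
\]
Thus $v_{n_{k+m}}\ge C^{-2}2^mv_{n_k}>0$. The forward orbit of $\psi(X)$ lies
in the compact set $\{G^+=0,\ G^-\le\max_XG^-\circ\psi\}$, on which $Df$ and
its inverse are bounded. So the ratios $v_{j+1}/v_j$ are bounded away from $0$
and $\infty$, uniformly in $x\in X$ and $j\ge0$. This gives \eqref{eq:exp} with
$\lambda=2^{1/N}$.
\end{proof}

Proposition~\ref{prop:X} proves (b). The remaining assertions of the main
theorem are contained in the next statement.

\begin{thm}\label{thm:final} Let $t>1$ be as in Proposition~\ref{prop:X}. Then
$\HH^{2+t}(J^+\cap W)>0$ for every open set $W$ meeting $J^+$. If
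$|\Jac f|\le1$, then for every saddle periodic point $p$ there is a compact
invariant hyperbolic set $\Lambda\subset J$ with
$\dim_H(\Lambda\cap W^u(p))\ge t$.
\end{thm}
\begin{proof} A small ball centered at a point of $J^+\cap W$ contains a point
outside $K^+$. The complex line through this point and the center gives an
affine transversal $\psi$ with image relatively compact in $W$. Let $u\in\C^2$
be a vector not parallel to this line. A locally uniform limit of harmonic
functions is harmonic, so by Lemma~\ref{lem:basic} the maps $\psi+\zeta u$ are
transversals for all small $\zeta\in\C$. Their images lie in distinct fibers of
a linear projection $\pi:\C^2\to\C$, and each of them meets $J^+\cap W$ in a
set of positive $\HH^t$ measure. The first assertion now follows from
Eilenberg's inequality \cite[Theorem~7.7]{Ma},
\[
\int_\C^*\HH^t\big(J^+\cap W\cap\pi^{-1}(\zeta)\big)\,d\HH^2(\zeta)
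\le \mathrm{const}\cdot\HH^{2+t}(J^+\cap W).
\]

Let $|\Jac f|\le1$ and let $p$ be a saddle of period $m$. There is an injective
holomorphic immersion $\xi$ of $\C$ onto $W^u(p)$ with $\xi(0)=p$ and
$f^m(\xi(z))=\xi(\mu z)$, where $|\mu|>1$. Moreover,
$\overline{W^u(p)}=J^-$ by \cite{BS2}. By Liouville's theorem, $W^u(p)$ is not
contained in the compact set $K^+\cap K^-$. So $\psi(z)=\xi(Rz)$ is a
transversal for large $R$. Take $X$ from Proposition~\ref{prop:X} and put
\[
\Lambda=\overline{\bigcup_{j\in\Z}f^j(\psi(X))}.
\]
This is a compact invariant subset of $J$, and
$\dim_H(\Lambda\cap W^u(p))\ge\dim_H(\psi(X))\ge t$.

For $j\le0$ and $x\in X$, the functional equation for $\xi$ shows that
$\|(f^j\circ\psi)'(x)\|$ is uniformly comparable to $|\mu|^{j/m}$. Hence,
with smaller $c>0$ and $\lambda>1$, inequality \eqref{eq:exp} holds for all
$j\in\Z$. By continuity,
\[
\|Df^l(z)\|\ge c\lambda^l\qquad\text{for }z\in\Lambda,\ l\ge0.
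\]
As a real linear map, $Df^l(z)$ has singular values
$\sigma_1=\sigma_2\ge\sigma_3=\sigma_4$ with
$\sigma_2\sigma_3=|\Jac f|^l\le1$. Thus
$\sigma_3/\sigma_2\le c^{-2}\lambda^{-2l}$ on $\Lambda$. By
\cite[Theorem~A]{BG}, uniform exponential decay of this ratio on a compact
invariant set is equivalent to the existence of a dominated splitting
$E^u\oplus E^s$ into continuous invariant bundles of real planes, with $E^u$
dominating. Such a splitting is unique, so it is preserved by multiplication by
$i$, and both planes are complex lines. The angle between them is bounded
below. Therefore $\|Df^l|_{E^u}\|$ is comparable to $\|Df^l\|$, and
$\|Df^l|_{E^u}\|\,\|Df^l|_{E^s}\|$ is comparable to $|\Jac f|^l\le1$. So $E^u$
is uniformly expanded and $E^s$ is uniformly contracted.
\end{proof}

We now drop the assumption that (a) fails, and verify it in the three cases of
the corollary. We use the fact that for every saddle periodic point $p$, every
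embedded transversal has a transverse intersection with $W^s(p)$ (see
\cite{BLS}, \cite[Lemma~5.1]{DL} and \cite[\S2.1]{CD}). The argument with
hedgehogs in case (ii) is adapted from the proof of
\cite[Proposition~2.5]{CD}.

\begin{proof}[Proof of the Corollary] Suppose that $\psi$ is a transversal with
values in $K^-$ and that $J_\psi$ is totally disconnected. Restricting $\psi$
to a smaller disc, we may assume that it is an embedding. By
Lemma~\ref{lem:basic}, the set $\psi^{-1}(K^+)=J_\psi$ is totally disconnected.
Fix a saddle periodic point $p$. By the fact just recalled and the inclination
lemma, every compact disc in $W^u(p)$ is a $C^1$ limit of discs contained in
the sets $f^n(\psi(\D))$, $n\ge0$.

(i) Since $W^u(p)$ is dense in $J^-$, it meets $\inter K^+$. Then so does
$f^n(\psi(\D))$ for some $n$. Hence $\psi^{-1}(K^+)$ has non-empty interior,
a contradiction.

(ii) Passing to an iterate, we may assume that the given periodic point $q$ is
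fixed. If it is attracting, then $q\in J^-\cap\inter K^+$ by \eqref{eq:int},
and (i) applies. Otherwise, one eigenvalue of $Df(q)$ has modulus $1$ and the
other has modulus less than $1$. By \cite[Theorem~A]{FLRT}, a local center
manifold of $q$ then contains a non-degenerate invariant continuum $H\ni q$,
the hedgehog. The local strong stable manifolds of the points of $H$ form a
lamination by holomorphic discs transverse to the center manifold. All its
leaves lie in $K^+$.

The leaf through $q$ is not contained in $K^-$. Otherwise the whole strong
stable manifold of $q$, which is an immersed copy of $\C$, would lie in the
compact set $K^+\cap K^-$. As $q\in K^-$, this leaf is a transversal for
$f^{-1}$, so it has a transverse intersection with $W^u(p)$. Consequently, it
has a transverse intersection with $f^n(\psi(\D))$ for some $n$. The holonomy
of the lamination maps a neighborhood of $q$ in $H$ continuously and
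injectively into $f^n(\psi(\D))\cap K^+$. This neighborhood contains a
non-degenerate continuum, and we again have a contradiction.

(iii) The B\"ottcher function $\varphi^+$ is holomorphic in an open region
which absorbs every forward orbit outside $K^+$, and there
$\log|\varphi^+|=G^+$. By \cite[Theorems~0.2, 2.1 and~4.1]{BS6}, assumption
(iii) implies that it extends continuously to $J^-\setminus K^+$, with
$\varphi^+\circ f=(\varphi^+)^d$. By \eqref{eq:int}, we have
$K^-\setminus K^+=J^-\setminus K^+$. So $h=\varphi^+\circ\psi$ is defined and
continuous on $\D\setminus J_\psi$. The identity
$h^{d^n}=\varphi^+\circ f^n\circ\psi$, used locally for large $n$, shows that
$h$ is holomorphic and $\log|h|=g_\psi$.

Since $J_\psi$ is totally disconnected, there is a smooth Jordan curve
$\sigma\subset\D\setminus J_\psi$ surrounding a point of $J_\psi$. We have
$h=(\varphi^+\circ f^{-n}\circ\psi)^{d^n}$ for every $n\ge0$, so the winding
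number of $h(\sigma)$ around $0$ is divisible by every power of $d$, and
therefore equals zero. Hence the flux of the gradient of $g_\psi$ through
$\sigma$ is zero, and the positive measure $\Delta g_\psi$ has no mass inside
$\sigma$. Thus $g_\psi$ is harmonic there, contrary to Lemma~\ref{lem:basic}.

In all three cases (a) fails, so (b) holds. Finally, a map with an attracting
cycle satisfies (ii), and the boundary of the basin of this cycle is $J^+$.
\end{proof}

\end{document}
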